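\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Stability of FPUT packets up to the inverse specific energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a class of periodic FPUT chains, containing the $\alpha$-model, with $N$ particles and small total energy $E$. We prove that, if only modes of wave number at most $\theta_*$ are initially excited, then the fraction of the energy found above any fixed $\theta>\theta_*$ is $O(E+E|t|/N)$ for $|t|\le E^{-K}$. Here $K$ is arbitrary and the constants do not depend on $N$. The packet thus survives for times of order $\min\{N/E,E^{-K}\}$, whereas the times known so far in this regime were shorter than $E^{-1}$. We also prove that the scale $N/E$ is optimal. The proof is based on interaction Morawetz estimates and does not use the Toda lattice.
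\end{abstract}

\section{Introduction}

Fermi, Pasta, Ulam and Tsingou \cite{FPU55} observed that the energy given to the long waves of a weakly anharmonic chain stays among the long waves for a surprisingly long time. How this time depends on the number $N$ of particles and on the total energy $E$ is only partly understood (see the survey \cite{BCM26}). For $E\les N^{-3}$, persistence of the packet was proved in \cite{BP06}, and Bambusi and Maspero \cite{BM16} extended it to times of the order of the inverse specific energy $N/E$. Energies which are small independently of $N$ were reached only recently, by Bambusi and Ponno \cite{BP26}. Their theorem covers times of order $E^{-(1-\epsilon/2)}$, and they ask whether the packet lives longer. To our knowledge this is the best result available in that regime.

Here we prove that, for $E$ small independently of $N$, the packet persists up to times of order
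\[
\min\{N/E,\ E^{-K}\}\ ,\qquad K\text{ arbitrary}.
\]
Thus the time scale of \cite{BM16} holds whenever $N$ is bounded by a power of $1/E$, and for longer chains the lifetime exceeds every power of $1/E$. We also construct low frequency data which lose a fixed fraction of their energy within the time $N/E$.

The papers \cite{BM16,BP26} estimate the drift of integrals of the Toda lattice along the FPUT flow. The drift is quartic, and in \cite{BP26} it is bounded by $E^2$ at each instant. Such a rate, however, requires the energy to be concentrated in space, and waves with different group velocities overlap only briefly during each trip around the ring. We show that the time average of the drift is of order $E^2/N$.

We follow the scheme introduced by Ifrim and Tataru \cite{IT22,IT24} for cubic defocusing equations on the line. Frequency localized conservation laws are corrected by normal forms and inserted in an interaction Morawetz functional \cite{CKSTT,PV09}, whose derivative controls a bilinear $L^2$ norm and an $L^6$ norm. (For the periodic form of the functional see the div--curl lemma of \cite{WZ23}.) Their theorems do not apply to the chain, which has a quadratic nonlinearity, nontrivial four wave resonances, and solitary waves of arbitrarily small energy. Three further ingredients are needed. First, we never estimate the interaction of long waves among themselves. Their interaction with short waves is controlled through the quasi-momentum, which is conserved by all interactions involving only long waves. Second, the terms of degree five and six are identified by evaluating them on Stokes waves. Third, the estimates do not close at a fixed frequency cutoff. Each round gains a factor $E^{1/2}$ and uses slightly longer waves, and we iterate $2K$ times.

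Let us mention some other related work. The cubic correction to the energy of a smooth packet was used in \cite{MBC14} to study the chain at thermal equilibrium; see also \cite{GMMP20}. Dispersive estimates are used in \cite{KL26,HJ26} to justify the KdV limit of the infinite chain. The resonances behind our optimality result are the umklapp processes of kinetic theory \cite{LS08}.

The results are stated in Section 2, and the main technical estimate in Section 3. In Section 4 we construct the conservation laws and in Section 5 we compute their interaction. Section 6 contains the iteration. The stability theorem is deduced in Section 7 and its optimality is proved in Section 8. One explicit computation is postponed to the Appendix.

\section{Main result}

Consider the periodic chain with Hamiltonian
\begin{equation}
H(p,q)=\sum_{j\in\Z/N\Z}\Big(\frac{p_j^2}{2}+V(r_j)\Big)\ ,\qquad r_j:=q_{j+1}-q_j\ ,
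\end{equation}
restricted to $\sum p_j=\sum q_j=0$. The potential is $C^\infty$ near the origin, with
\[
V(0)=0\ ,\qquad V'(r)=r+\alpha r^2+\beta r^3+O(r^4)\ .
\]
For the stability result we assume
\begin{equation}\label{defoc}
3\beta<4\alpha^2\ .
\end{equation}
The model of \cite{BP26} has $\alpha=-1/2$ and $\beta=0$. Let $\hat p_k,\hat q_k$ be the unitary discrete Fourier transforms of $p,q$, and put
\[
\theta_k:=\frac{\pi k}{N}\ ,\qquad E_k:=\frac{|\hat p_k|^2+4\sin^2\theta_k\,|\hat q_k|^2}{2}\ ,\qquad H_2:=\sum_{k=1}^{N-1}E_k\ .
\]
We denote by $\cE$ the initial value of $H_2$. Near the origin $|H-H_2|\le CH_2^{3/2}$, so $\cE=E+O(E^{3/2})$. For the same reason there is $\cE_0\in(0,1)$, depending only on $V$, such that the solutions with $\cE\le\cE_0$ are global and fulfill $H_2\le2\cE$.

Given a real $\chi\in C_c^\infty(0,\pi)$ with $\chi(\pi-\theta)=\chi(\theta)$, and given $\theta\in(0,\pi/2)$, define the energy of a smooth packet and the energy above $\theta$ by
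\[
\cE_\chi:=\sum_{k}\chi(\theta_k)^2E_k\ ,\qquad
\cE_{\ge\theta}:=\sum_{\theta\le\theta_k\le\pi-\theta}E_k\ .
\]

\begin{theorem}\label{main}
Assume \eqref{defoc}. For any $\chi$ as above and any $K\in\N$ there exists $C=C(V,\chi,K)$ such that, for all $N\ge2$ and all data with $0<\cE\le\cE_0$,
\begin{equation}\label{smooth}
\Big|\sqrt{\cE_\chi(t)}-\sqrt{\cE_\chi(0)}\Big|\le C\,\cE\sqrt{1+\frac{|t|}{N}}\ ,\qquad |t|\le\cE^{-K}\ .
\end{equation}
In particular, if $0<\theta_*<\theta<\pi/2$ and
\begin{equation}\label{ini}
E_k(0)=0\quad\text{for}\quad\theta_*<\theta_k<\pi-\theta_*\ ,
\end{equation}
then, with $C=C(V,\theta_*,\theta,K)$,
\begin{equation}\label{leak}
\frac{\cE_{\ge\theta}(t)}{\cE}\le C\Big(\cE+\frac{\cE}{N}|t|\Big)\ ,\qquad |t|\le\cE^{-K}\ .
\end{equation}
\end{theorem}

The next theorem applies unless $V$ agrees with a Toda potential (or with the harmonic one) up to fourth order. In particular it applies to the $\alpha$-model.

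\begin{theorem}\label{sharp}
Assume $3\beta\ne2\alpha^2$. For any sufficiently small $\theta_*>0$ there exist $c,c'>0$ and infinitely many integers $N_0$ with the following property. For every multiple $N$ of $N_0$ there is a datum fulfilling \eqref{ini}, with $\cE=c'N/N_0^2$, such that
\[
\cE_{\ge3\theta_*/2}(t)\ge c\,\cE\quad\text{for some}\quad 0<t\le N/\cE\ .
\]
\end{theorem}

\begin{remark}
Given $a\ge1$, take $N\asymp N_0^{2a/(a+1)}$. Then $\cE\to0$ and $N\asymp\cE^{-a}$. Along such sequences the two theorems show that the shortest lifetime of a packet is exactly of order $N/\cE$.
\end{remark}

\begin{remark}
The main theorem of \cite{BP26} bounds the fraction of energy in a packet at $\theta>\theta_*$ by $C(\sin\theta_*/\sin\theta)^{2s}$, for $|t|\les\cE^{-(1-\epsilon/2)}$. Under its hypotheses this bound is at least of order $\cE^{\epsilon/2}$. For fixed $s,\theta_*,K$ and small $\cE$, Theorem \ref{main} gives the same bound, for all $\theta>\theta_*$ at once, up to the time $\min\{cN/\cE,\cE^{-K}\}$. Indeed the bound is trivial for $\theta$ close to $\theta_*$, and otherwise it follows from \eqref{leak}. Unlike \cite{BP26}, we do not track the dependence of the constants on $s$ and $\theta_*$.
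\end{remark}

\begin{remark}
Condition \eqref{defoc} says that the nonlinear Schr\"odinger equation for the modulation of a plane wave \cite{Tsu72} is defocusing at every wave number. The opposite inequality is James' condition for the existence of small breathers \cite{Jam03}. Theorem \ref{main} does not cover the $\beta$-model with $\beta>0$, nor the thermodynamic limit. We do not know whether the restriction $|t|\le\cE^{-K}$ can be removed.
\end{remark}

\section{Space-time estimates for the short waves}

Fix $K$. By reversibility it is enough to consider $t\ge0$. Put
\[
R:=\sqrt\cE\ ,\qquad 0<T\le R^{-2K}\ ,\qquad A:=R^4(1+T/N)\ .
\]
In Sections 3--7 the constants implicit in $\les$ may depend on $V$, $K$ and on the symbols involved, but not on $N$, $T$ or the solution.

We interlace the variables (as is done for the Toda lattice in \cite{KL26}), setting $u_{2j}:=r_j$ and $u_{2j-1}:=p_j$. Then $u$ is $2N$-periodic and $\|u\|_{\ell^\infty}\le\|u\|_{\ell^2}\le2R$. Let
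\[
\T:=\R/2\pi\Z\ ,\quad Z:=\{0,\pi\}\subset\T\ ,\quad\omega(\theta):=2\sin\theta\ ,\quad v(\theta):=\cos\theta\ .
\]
The sign $\equiv$ denotes congruence modulo $\pi$. The two points of $Z$ correspond to long waves travelling in the two directions. Write $u_n=\sum_\theta\hat u(\theta)e^{in\theta}$, with $\theta\in\frac\pi N\Z/2\pi\Z$. Then
\begin{equation}\label{Ek}
E_k=N\big(|\hat u(\theta_k)|^2+|\hat u(\theta_k+\pi)|^2\big)\ .
\end{equation}
Let $r+\sum_{l=2}^{2K+2}\alpha_lr^l$ be the Taylor polynomial of $V'$. Up to an error which is $O(R^{2K+3})$ in $\ell^2_n$, the equations of motion are
\begin{equation}\label{eq}
\partial_t\hat u(\theta)=i\omega(\theta)\Big(\hat u(\theta)+\sum_l\frac{\alpha_l}2\sum_{\theta_1+\dots+\theta_l\equiv\theta}\hat u(\theta_1)\cdots\hat u(\theta_l)\Big)\ .
\end{equation}

A \emph{symbol} of degree $d$ is a function $a\in C^\infty(\T^d)$. It is \emph{short} if it vanishes near $Z^d$. On $\T^d$ we write $\omega_i=\omega(\theta_i)$, $v_i=v(\theta_i)$, and similarly for other functions of one variable. We set
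\[
\sigma:=\sum\theta_i\ ,\qquad\Omega:=\sum\omega_i\ ,\qquad\Gamma_d:=\{\sigma\in Z\}\ .
\]
The \emph{density} with symbol $a=\sum_{h\in\Z^d}\check a(h)e^{ih\cdot\theta}$ is
\[
[a]_n:=\sum_h\check a(h)u_{n+h_1}\cdots u_{n+h_d}=\sum_{\theta_1,\dots,\theta_d}a\,\hat u(\theta_1)\cdots\hat u(\theta_d)e^{in\sigma}\ .
\]
For $d\ge2$ one has $\|[a]\|_{\ell^1}\les R^d$. Let $\|w\|_p^p:=\int_0^T\sum_{n=1}^{2N}|w_n|^p\,dt$. The stability theorem rests on the following estimate.

\begin{theorem}\label{tech}
Assume \eqref{defoc}. For all short symbols $\chi$ of degree $1$ and $b$ of degree $2$,
\begin{equation}\label{st}
\|[\chi]\|_6^6+\|[(v_1-v_2)b]\|_2^2\les A\ .
\end{equation}
\end{theorem}

From now on a density $F$ is a finite sum of homogeneous ones, and $F_d$ is its \emph{symmetrized} symbol of degree $d$. We often identify densities with their symbols. Products and complex conjugates of densities are densities, and a product is short if one factor is. We put
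\[
\iint F:=\int_0^T\sum_{n\text{ even}}[F]_n\,dt\ .
\]
This depends only on the restrictions of the $F_d$ to $\Gamma_d$.

At even sites, the derivative of $[a]$ along \eqref{eq} is $[\cL a]$, where $\cL=i(\Omega+\cN)$ and, for symmetric $a$ of degree $d$,
\begin{equation}\label{N}
\cN a=\sum_l\frac{d\,\alpha_l}{2}\operatorname{Sym}\sum_{\eta\equiv\theta_1+\dots+\theta_l}\omega(\eta)\,a(\eta,\theta_{l+1},\dots,\theta_{l+d-1})\ .
\end{equation}
The operator $\cN$ raises the degree and preserves shortness. It maps even symbols to odd ones, parity referring to the simultaneous reflection of all the variables. Along the true flow, for $d\ge2$, there is an additional error $O(R^{2K+4})$ in $\ell^1$. Its time integral is $O(R^4)$.

\section{Construction of the conservation laws}

We start with the resonances. The addition formulae give
\begin{align}
|\Omega|&=8\prod_{i}\Big|\sin\frac{\theta_i-\sigma}2\Big|\ \ge\prod_i|\sin\theta_i|&&\text{on }\Gamma_3\ ,\label{O3}\\
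|\Omega|&=8\prod_{i<j\le3}\Big|\sin\frac{\theta_i+\theta_j}2\Big|&&\text{on }\Gamma_4\cap\{\sigma=0\}\ .\label{O4}
\end{align}
So on $\Gamma_3\setminus Z^3$ the zeros of $\Omega$ are simple, and they are the permutations of $(\theta,-\theta,\zeta)$, $\zeta\in Z$. The three sums in \eqref{O4} are local coordinates, hence:
\begin{itemize}
\item[(D)] a smooth symmetric function on $\Gamma_4\cap\{\sigma=0\}$ which vanishes at all the points $(\theta,-\theta,\theta',-\theta')$ is $\Omega$ times a smooth function.
\end{itemize}

A pair $(\theta,\theta')\notin Z^2$ is \emph{transversal} if $v(\theta)\ne v(\theta')$. A point of $\T^d$ has \emph{type} $(k,l)$ if its entries include $k$ disjoint transversal pairs and $l$ further entries outside $Z$. The points of a given type form an open set. Let $\Delta_4,\Delta_5,\Delta_6$ be the sets of all permutations of, respectively,
\[
(\theta,\theta,-\theta,-\theta)\ ,\quad(\theta,\theta,-\theta,-\theta,\zeta)\ ,\quad(\theta,\theta,\theta,-\theta,-\theta,-\theta)\ ,\qquad\theta\notin Z,\ \zeta\in Z\ .
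\]

\begin{lemma}\label{geom}
(i) For $d\ge6$, every point of $\Gamma_d\setminus Z^d$ has type $(2,0)$, $(1,3)$ or $(0,6)$.

(ii) Let $4\le d\le6$, let $a$ be a short symmetric symbol and $\cU$ a neighbourhood of $\Delta_d$. Then on $\Gamma_d$
\[
a=\Omega g+a'+a''\ ,
\]
where $g,a',a''$ are short symmetric symbols, $a'$ is supported in the points of type $(2,0)$, and $a''$ is supported in $\cU$.
\end{lemma}

\begin{proof}
Take a point of $\Gamma_d\setminus Z^d$, $d\ge4$, which is not of type $(2,0)$. Since $\sigma\in Z$, at least two entries are outside $Z$. They are transversal to any entry in $Z$, so at most one entry is in $Z$. Hence there are no two disjoint pairs on each of which $v$ takes distinct values, and this forces $v$ to be constant on $d-1$ entries. Up to the order, the point is $(\pm\theta,\dots,\pm\theta,\xi)$ with $\theta\notin Z$. This gives (i).

Let $l$ be the sum of the $d-1$ signs. Then $\xi\equiv-l\theta$ and $\Omega=l\omega(\theta)\pm\omega(l\theta)$. Since
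\begin{equation}\label{sin}
|\sin l\theta|<|l\sin\theta|\qquad(|l|\ge2,\ \theta\notin Z)\ ,
\end{equation}
$\Omega$ vanishes only if $l=0$ and $\xi\in Z$, or if $l=\pm1$ and $\xi=-l\theta$. For $d\le6$ these are the points of $\Delta_d$. So $\{\Omega\ne0\}$, the points of type $(2,0)$ and $\cU$ cover $\Gamma_d\setminus Z^d$. A symmetric partition of unity gives (ii).
\end{proof}

A \emph{weight} is a real even $\phi\in C^\infty(\T)$ such that $f:=\omega\phi$ equals $c(\theta-\zeta)$ near each $\zeta\in Z$, with the same constant $c$ at both points. Short weights are those with $c=0$. The other ones correspond to the quasi-momentum of the long waves.

Fix an even cutoff $\varrho$, equal to $1$ near $0$ and supported in $(-\pi/2,\pi/2)$, and put
\begin{equation}\label{m2}
m_2:=\tfrac12(\phi_1+\phi_2)\varrho(\sigma)\ .
\end{equation}
Near $\Gamma_d$, $d\ge3$, write $\sigma\equiv s$ with $s$ small. Then \eqref{N} gives
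\begin{equation}\label{Nm2}
(\cN m_2)_d=-\frac{\alpha_{d-1}}{d}\sum_{i=1}^d\omega(\theta_i-s)\frac{\phi(\theta_i-s)+\phi(\theta_i)}2\ .
\end{equation}
On $\Gamma_d$ this is $-\frac{\alpha_{d-1}}d\sum f_i$, which vanishes near $Z^d$ by the definition of a weight.

\begin{lemma}\label{law}
For any weight $\phi$ there are densities $m=m_2+\dots+m_5$, $j=j_2+j_3+\cdots$ and $S=S_4+S_5+\cdots$ such that
\begin{equation}\label{cons}
\cL m=i\omega(\sigma)j+S\ .
\end{equation}
The symbols $m_2,m_3,j_2,j_3$ are even, and
\begin{equation}\label{m3}
m_3=\frac\alpha3\,\frac{f_1+f_2+f_3}{\Omega}\quad\text{on }\Gamma_3\ .
\end{equation}
The symbol $S_4$ is supported in the points of type $(2,0)$, and every $S_d$ in the union of the types $(2,0)$, $(1,3)$, $(0,6)$. If $\phi$ is short, so are $m$ and $j$.
\end{lemma}

\begin{proof}
Since $\omega(\sigma)$ vanishes simply, and exactly on $\Gamma_d$, it is enough to obtain $(\cL m)_d=S_d$ on $\Gamma_d$ and to define $j_d$ by division. For $d=2$ one has $\Omega m_2=0$ on $\Gamma_2$.

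The numerator of \eqref{m3} vanishes near $Z^3$ and at the points $(\theta,-\theta,\zeta)$. So \eqref{m3} is smooth, and we extend it to a short, even, symmetric symbol. Then $(\cL m)_3=0$ on $\Gamma_3$.

For $d\ge4$ the symbol $(\cN m)_d$ involves only $m_2,\dots,m_{d-1}$. Since $m_3,m_4,m_5$ are chosen short, it agrees on $\Gamma_d$ with a short symbol. For $d=4$ it is odd and symmetric, so it vanishes at the points $(\theta,-\theta,\theta',-\theta')$. By (D) we can cancel it on $\{\sigma=0\}$ by the choice of $m_4$. The component $\{\sigma=\pi\}$ does not meet $\Delta_4$, and there Lemma \ref{geom}(ii) provides $m_4=-g$ and $S_4=ia'$. For $d=5$ we use Lemma \ref{geom}(ii), taking for $\cU$ the points of type $(1,3)$. For $d\ge6$ we use Lemma \ref{geom}(i).
\end{proof}

The density with symbol $i\omega(\sigma)j$ is $[j]_{n+1}-[j]_{n-1}$. We denote by $J:=j\cos\sigma$ the symbol of $\frac12([j]_{n+1}+[j]_{n-1})$. When needed, the weight is indicated by a superscript.

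\section{Computation of the interaction density}

For a short weight $\phi$ and any weight $\psi$ define the short density
\begin{equation}
Q:=m^\phi J^\psi-J^\phi m^\psi\ .
\end{equation}
We will see that $\iint Q$ is small, so we want to compare $Q$ with a positive density.

We first consider the quartic part. For a density $F$ put
\[
F^\sharp(\theta_1,\theta_2):=6F_4(\theta_1,-\theta_1,\theta_2,-\theta_2)\ .
\]
One has $J_2=(\Omega\cos\sigma/\omega(\sigma))\,m_2$. The factor in brackets is even, is independent of the weight, and equals $v(\theta)$ at $(\theta,-\theta)$. So only the $8$ permutations pairing $\theta_1$ with $-\theta_1$ contribute to $Q^\sharp$. Recalling the support of $\varrho$, we get
\begin{equation}\label{Q4}
Q^\sharp=(v_2-v_1)(\phi_1\psi_2-\psi_1\phi_2)\ ,\qquad Q_4=0\ \text{ on }\{\sigma=\pi\}\ .
\end{equation}

To identify the higher terms we use Stokes waves as test sequences. They need not be periodic, since densities, and identities between their symbols, make sense on any finite sum of plane waves. Fix $\theta\in(0,\pi)$ and $y_0,y_\pi\in\R$. Below, $\zeta$ runs over $Z$ and $\eta$ over the two points of $\T$ with $\eta\equiv2\theta$. Put
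\begin{equation}\label{z}
z_\eta:=\frac\alpha2\,\frac{\omega(\eta)}{2\omega(\theta)-\omega(\eta)}\ ,\qquad z_\zeta:=y_\zeta-\frac{\alpha v(\zeta)}{v(\zeta)-v(\theta)}\ ,
\end{equation}
\[
U_n:=2\eps\cos(n\theta+\varphi)+\eps^2\Big(2\sum_\eta z_\eta\cos(n\eta+2\varphi)+\sum_\zeta z_\zeta e^{in\zeta}\Big)+\eps^3U^{(3)}_n\ .
\]
Here $U^{(3)}$ is a combination of the functions $\cos(n\xi+l\varphi)$ with $(l,\xi)=(1,\theta+\pi)$, $(3,3\theta)$, $(3,3\theta+\pi)$. We choose it, together with $\nu=\omega(\theta)+\eps^2\nu_2$, so that $U$ solves \eqref{eq} up to $O(\eps^4)$ when $\partial_t$ is replaced by $\nu\partial_\varphi$.

This choice is possible. At order $\eps^2$ the equation is the definition of $z_\eta$, while $z_\zeta$ is free because $\omega(\zeta)=0$. At order $\eps^3$ the harmonic $(1,\theta)$ determines $\nu_2$, and for the other three the divisor $l\omega(\theta)-\omega(\xi)$ is nonzero, see \eqref{sin}.

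At even sites, a density $F$ evaluated on $U$ has the form $\sum_lF^{(l)}e^{il\Phi}$, with $\Phi:=n\theta+\varphi$. Its \emph{mean} $\mean F:=F^{(0)}$ is a polynomial in $\eps$, with coefficients continuous in $\theta$, and depends only on the restrictions of the $F_d$ to $\Gamma_d$. If $F$ starts at degree $d$, then
\begin{equation}\label{LU}
(\cL F)^{(l)}=il\nu F^{(l)}+O(\eps^{d+3})\ .
\end{equation}
The parameter $\eps$ is only used to compare coefficients, and is unrelated to $R$.

\begin{lemma}\label{flux}
For any weight $\phi$ one has $\mean m=2\eps^2\phi(\theta)+O(\eps^3)$ and
\[
\mean{J-v(\theta)m}=\eps^4\Big(-\gamma(\theta)\phi'(\theta)+\Theta\phi(\theta)+\sum_\zeta\big(v(\zeta)-v(\theta)\big)y_\zeta^2\,\phi(\zeta)\Big)+O(\eps^5)\ ,
\]
where $\Theta=\Theta(\theta,y_0,y_\pi)$ does not depend on $\phi$, and
\[
\gamma(\theta):=\frac{2\alpha^2(1+\sin^2\theta)-3\beta\sin^2\theta}{2\sin\theta}\ .
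\]
\end{lemma}

The proof is in Appendix \ref{app}. Assumption \eqref{defoc} is used only to ensure that $\gamma>0$ on $(0,\pi)$.

The next lemma uses the fact that, on a travelling wave, the mean of a determinant of conservation laws factorizes. This is familiar from compensated compactness and from \cite{Zam04}.

\begin{lemma}\label{meanQ}
One has
\[
\mean Q=2\eps^6\Big(\gamma(\theta)(\psi\phi'-\phi\psi')(\theta)+\sum_\zeta Q^\sharp(\theta,\zeta)\,y_\zeta^2\Big)+O(\eps^7)\ .
\]
\end{lemma}

\begin{proof}
By continuity we may assume $\theta\notin\pi\mathbb Q$. On $U$ one has $S=O(\eps^5)$, because $S_4$ vanishes when all its entries are $\pm\theta$. The terms contributing to the $l$-th harmonic have $\sigma\equiv l\theta$. So \eqref{cons} and \eqref{LU} give
\[
J^{(l)}=\tfrac12l\nu\cot(l\theta)\,m^{(l)}+O(\eps^5)\ ,\qquad l\ne0\ .
\]
The factor is even in $l$ and is the same for both weights. Hence the harmonics $l\neq0$ cancel in $\mean Q$ up to $O(\eps^7)$, and what remains is
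\[
\mean{m^\phi}\mean{J^\psi-v(\theta)m^\psi}-\mean{J^\phi-v(\theta)m^\phi}\mean{m^\psi}\ .
\]
Insert Lemma \ref{flux}. The terms containing $\Theta$ cancel, and \eqref{Q4} gives the result.
\end{proof}

We now construct the positive densities. Let $\cB$ be the set of the symmetric symbols $b=(v_1-v_2)\tilde b$ with $\tilde b$ short. For $b\in\cB$ and $h=0,1$ put
\[
B^h:=[e^{ih\sigma}b]\ ,\qquad P_b:=\tfrac12\big(|B^0|^2+|B^1|^2\big)\ ,\qquad G_b:=\sum_{\pm,\pm}|b(\pm\theta_1,\pm\theta_2)|^2\ .
\]
Before symmetrization, the symbol of $P_b$ is $\frac12(1+e^{i\sigma})b(\theta_1,\theta_2)\overline{b(-\theta_3,-\theta_4)}$. Since $b(\theta,\pm\theta)=0$, we find
\begin{equation}\label{P4}
P_b^\sharp=G_b\ ,\qquad(P_b)_4=0\ \text{ on }\{\sigma=\pi\}\ ,\qquad\iint P_b=\tfrac12\|[b]\|_2^2\ .
\end{equation}

Given $w\in C_c^\infty(0,\pi)$, there is a product $M_{k,l}(w)$ of $k+l$ short densities of degree one which on $U$ equals
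\[
\eps^{k+l}w(\theta)e^{i(k-l)\Phi}+O(\eps^{k+l+1})\ .
\]
It suffices to use $k$ symbols supported in $(0,\pi)$ and $l$ supported in $(-\pi,0)$.

On $U$ one has
\begin{equation}\label{BU}
B^h=2\eps^3\sum_{\zeta,\pm}y_\zeta\,b(\pm\theta,\zeta)e^{ih(\zeta\pm\theta)}e^{\pm i\Phi}+\eps^3\sum_{l=\pm1,\pm3}w^h_l(\theta)e^{il\Phi}+O(\eps^4)\ ,
\end{equation}
where the $w_l^h$ are independent of $y_0,y_\pi$ and belong to $C_c^\infty(0,\pi)$, because $b$ is short. We remove the second sum by setting
\[
\widetilde B^h:=B^h-\sum_{k+l=3}M_{k,l}(w^h_{k-l})\ ,\qquad\widetilde P_b:=\tfrac12\big(|\widetilde B^0|^2+|\widetilde B^1|^2\big)\ .
\]
Then $\widetilde P_b$ is short and nonnegative, it has the same quartic part as $P_b$, and
\begin{equation}\label{meanP}
\mean{\widetilde P_b}=2\eps^6\sum_\zeta G_b(\theta,\zeta)\,y_\zeta^2+O(\eps^7)\ .
\end{equation}

\section{Proof of the space-time estimates}

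Let $(H_\mu)$ be the statement of Theorem \ref{tech}, for all short $\chi$ and $b$, with $A$ replaced by
\[
\Lambda:=R^{-\mu}A\ .
\]
The left hand side of \eqref{st} is $O(TR^4)$, so $(H_{2K})$ holds. We prove that $(H_\mu)$ implies $(H_{\mu-1})$ for $\mu\ge1$.

\begin{lemma}\label{holder}
Assume $(H_\mu)$, $\mu\ge0$, and let $(k,l)$ be $(2,0)$, $(1,3)$ or $(0,6)$. If a symbol $a$ of degree $d$ is supported in the points of type $(k,l)$, then
\[
\|[a]\|_1\les R^{d-2k-l}\Lambda\ .
\]
For $k\geq1$ the same bound holds for $[(v_1-v_2)a]$, if on the support of $a$ one has $\theta_1,\theta_2\notin Z$ and $(\theta_3,\dots,\theta_d)$ has type $(k-1,l)$. In particular, $\|S\|_1\les\Lambda$ in Lemma \ref{law}.
\end{lemma}

\begin{proof}
The symbols $b$ supported in a given compact subset of $\T^2\setminus Z^2$ form a Fr\'echet space. The continuous seminorms $\Lambda^{-1/2}\|[(v_1-v_2)b]\|_2$, indexed by $N$, $T$ and the solution, are pointwise bounded on it. By the Banach--Steinhaus theorem they are all bounded by $C\|b\|_{C^r}$, for some $C$ and $r$.

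By a partition of unity we may suppose that $a$ has small support. Then $a$ is unchanged if we multiply it by suitable cutoffs, one for each of the $k$ pairs and one for each of the $l$ further entries. The former have the form $(v_i-v_j)b$ with $b$ short, and the latter are short. In the second case of the statement, the factor $v_1-v_2$ is supplied by the symbol.

Now expand $a$ in Fourier series. The $h$-th term is $\check a(h)$ times a product of $k$ bilinear densities, $l$ translates of short linear densities, and $d-2k-l$ translates of $u$. We estimate these in $L^2$, $L^6$ and $L^\infty$ respectively. Since $k/2+l/6=1$, H\"older's inequality gives the bound $C|\check a(h)|(1+|h|)^{kr}R^{d-2k-l}\Lambda$, which is summable in $h$.
\end{proof}

In the rest of the section we assume $(H_\mu)$ with $\mu\ge1$, so that $R^4\le A\le R\Lambda$.

\begin{lemma}\label{mor}
One has $|\iint Q|\les R\Lambda$.
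\end{lemma}

\begin{proof}
Let $\kappa$ be the $N$-periodic function with $\kappa(0)=0$ and $\kappa(x)=\frac12-\frac xN$ for $0<x<N$. It fulfills $\kappa(x)-\kappa(x-1)=\frac12(\delta_{x,0}+\delta_{x,1})-\frac1N$. The functional
\[
\mathcal M:=\sum_{x,x'\in\Z/N\Z}\kappa(x-x')\,[m^\phi]_{2x}[m^\psi]_{2x'}
\]
is $O(R^4)$. By \eqref{cons} and summation by parts,
\[
\dot{\mathcal M}=\sum_{n\text{ even}}[Q]_n+O\Big(\frac{R^4}N+R^2\big(\|S^\phi\|_{\ell^1}+\|S^\psi\|_{\ell^1}+R^{2K+4}\big)\Big)\ .
\]
Integrating and using Lemma \ref{holder}, we get $|\iint Q|\les A+R^2\Lambda$.
\end{proof}

Call a density $F=F_4+F_5+\cdots$ \emph{null} if it is short, $F^\sharp=0$, and $F_4=0$ on $\{\sigma=\pi\}$.

\begin{lemma}\label{red}
If $F$ is null, there are $c,c_0,c_\pi\in C_c^\infty(0,\pi)$ such that
\[
\mean F=\eps^6\big(c(\theta)+c_0(\theta)y_0+c_\pi(\theta)y_\pi\big)+O(\eps^7)\ .
\]
If these three functions vanish, then $|\iint F|\les R\Lambda$.
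\end{lemma}

\begin{proof}
If $g$ is short of degree at least $4$, then $\iint\cL g=O(R^4)$, and $\mean{\cL g}=O(\eps^7)$ by \eqref{LU}. So we may subtract such terms from $F$. We do this successively in degrees $4$, $5$, $6$, using (D) and Lemma \ref{geom}(ii). We are reduced to the case where, on the sets $\Gamma_d$,
\[
F_4=0\ ,\qquad F_5=F_5'+F_5''\ ,\qquad F_6=F_6'+F_6''\ .
\]
We choose the neighbourhood of $\Delta_5$ so that none of its points has three equal entries.

By Lemmas \ref{geom}(i) and \ref{holder}, the terms $F_5'$, $F_6'$ and those of degree at least $7$ contribute $O(R\Lambda)$ to $\iint F$. They contribute $O(\eps^7)$ to the mean, since a point of type $(2,0)$ has at least two entries different from $\pm\theta$. Moreover $F_5''$ vanishes at $\pm(\eta,\theta,-\theta,-\theta,-\theta)$. Therefore the coefficients of $\mean F$ of order less than $6$ vanish, and the coefficient of $\eps^6$ is
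\[
20F_6''(\theta,\theta,\theta,-\theta,-\theta,-\theta)+30\sum_\zeta z_\zeta F_5''(\theta,\theta,-\theta,-\theta,\zeta)\ .
\]
This proves the first claim. If $c=c_0=c_\pi=0$, it also shows that $F''_d=0$ on $\Delta_d$ for $d=5,6$.

Near a point of $\Delta_d$, ordered as in its definition, the functions $\theta_1$, $v_2-v_1$, \dots, $v_{d-1}-v_1$ are coordinates on $\Gamma_d$, because $v'\ne0$ outside $Z$. The set $\Delta_d$ is where all of them but the first vanish. So, after a partition of unity, $F_d''=\sum_{i=2}^{d-1}(v_1-v_i)a_i$ on $\Gamma_d$, with the $a_i$ supported near that point. The entries other than $\theta_1,\theta_i$ have type $(1,0)$ if $d=5$ and type $(0,3)$ if $d=6$. In both cases Lemma \ref{holder} gives the bound $R\Lambda$.
\end{proof}

\noindent{\it End of the proof of Theorem \ref{tech}.} Let $\chi_0\ge0$ be any even short symbol of degree one. Put $\chi:=\chi_0^3$ and $\phi:=\chi^2$.

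\smallskip
\emph{Step 1: the $L^6$ norm.} Take
\begin{equation}\label{b1}
\psi:=v\chi^2\ ,\qquad b:=8^{-1/2}\chi_1\chi_2(v_1-v_2)(\sgn\omega_1-\sgn\omega_2)\in\cB\ .
\end{equation}
Then $Q^\sharp=G_b=\chi_1^2\chi_2^2(v_1-v_2)^2$ and $\psi\phi'-\phi\psi'=\chi^4\sin\theta$. Since $\gamma>0$, we can define a short symbol by $g:=(2\gamma\sin\theta)^{1/6}\chi_0^2$ on $(0,\pi)$ and $g:=0$ elsewhere. The density
\[
F:=Q-\widetilde P_b-\tfrac12\big(|[g]|^6+|[e^{i\theta}g]|^6\big)
\]
is null by \eqref{Q4} and \eqref{P4}. Its mean is $O(\eps^7)$ by Lemma \ref{meanQ} and \eqref{meanP}. So Lemmas \ref{mor} and \ref{red} give
\[
\iint\widetilde P_b+\tfrac12\|[g]\|_6^6\les R\Lambda\ .
\]
For a suitable $\chi_0$, any given short linear density is a sum of convolutions of $[g]$ and $\overline{[g]}$ with summable kernels. This proves the $L^6$ part of $(H_{\mu-1})$. In particular $\|M_{k,l}(w)\|_2^2\les R\Lambda$ for $k+l=3$. Together with the bound on $\iint\widetilde P_b$, this yields
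\begin{equation}\label{bil}
\|[b]\|_2^2\les R\Lambda
\end{equation}
for the symbol \eqref{b1}.

\smallskip
\emph{Step 2: a long wave against a short one.} Let $\lambda\ge0$ be an even cutoff, equal to $1$ near $Z$. We take its support so close to $Z$ that $|v|$ is strictly larger on it than on the support of $\chi$. Near $\zeta\in Z$ put $\tau(\theta):=(\theta-\zeta)/\sin\theta$, so that $\tau(\zeta)=v(\zeta)$. Then $\psi:=\lambda^2\tau$ is a weight, and $(v_2-v_1)\tau_2>0$ on the support of $\chi_1\lambda_2$. Define
\begin{equation}\label{b2}
b:=\tfrac12\chi_1\lambda_2\sqrt{(v_2-v_1)\tau_2}+\tfrac12\chi_2\lambda_1\sqrt{(v_1-v_2)\tau_1}\in\cB\ .
\end{equation}
Again $G_b=Q^\sharp$, while $\psi\phi'-\phi\psi'=0$ because the supports are disjoint. So $Q-\widetilde P_b$ is null with mean $O(\eps^7)$, and $\iint\widetilde P_b\les R\Lambda$. As before, \eqref{bil} follows for the symbol \eqref{b2}.

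\smallskip
\emph{Step 3: every null $F$ fulfills $|\iint F|\les R\Lambda$.} Let $c,c_0,c_\pi$ be as in Lemma \ref{red}. Take $b$ as in \eqref{b2}, with $\chi>0$ on the supports of $c_0,c_\pi$, so that $b(\theta,\zeta)>0$ there. By \eqref{BU},
\[
\mean{\widetilde B^hM_{1,2}(w)}=2\eps^6w(\theta)e^{ih\theta}\big(b(\theta,0)y_0+(-1)^hb(\theta,\pi)y_\pi\big)+O(\eps^7)\ .
\]
Hence we can choose $w^0,w^1\in C_c^\infty(0,\pi)$ so that
\[
F_*:=M_{3,3}(c)+\widetilde B^0M_{1,2}(w^0)+\widetilde B^1M_{1,2}(w^1)
\]
has the same mean as $F$ up to $O(\eps^7)$. Steps 1 and 2 and H\"older's inequality give $|\iint F_*|\les R\Lambda$. Since $F_*$ is short and starts at degree $5$, Lemma \ref{red} applies to $F-F_*$.

\smallskip
\emph{Step 4: all bilinear densities.} Symmetrization does not change a density, so it remains to prove \eqref{bil} for every $b\in\cB$. By a symmetric partition of unity it is enough to treat two cases.
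\begin{itemize}
\item[(a)] $b$ is supported in $(\T\setminus Z)^2$. Let $b_0$ be the symbol \eqref{b1}, with $\chi_1\chi_2=1$ on the support of $b$.
\item[(b)] $b$ is supported in $\{b_0>0\}$, for a symbol $b_0$ of the form \eqref{b2}.
\end{itemize}
In both cases $G_b=\rho\,G_{b_0}$, with $\rho$ smooth, symmetric and even in each variable. (In case (a), $\rho=G_{\tilde b}$.) Take a constant $C>\max\rho$ and put $b':=b_0\sqrt{C-\rho}\in\cB$. By \eqref{P4}, $P_b+P_{b'}-CP_{b_0}$ is null. Step 3 gives
\[
\|[b]\|_2^2+\|[b']\|_2^2\le C\|[b_0]\|_2^2+O(R\Lambda)\les R\Lambda\ .
\]
Thus $(H_{\mu-1})$ holds. After $2K$ iterations we reach $(H_0)$. \qed

\section{Estimates on the energy of a packet}

\noindent{\it End of the proof of Theorem \ref{main}.} Extend $\chi$ with period $\pi$, so that it is even and short. Apply Lemma \ref{law} with $\phi=\chi^2$, and put $\cI:=\sum_{n\text{ even}}[m]_n$. Lemma \ref{holder} with $\mu=0$ gives
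\[
|\cI(T)-\cI(0)|\les\|S\|_1+R^4\les A\ .
\]
By \eqref{Ek}, the quadratic part of $\cI$ is $\cE_\chi=\frac12\|[\chi]\|_{\ell^2}^2$. The parts of degree $4$ and $5$ are $O(R^4)$.

For the cubic part, we claim that $m_3=\sum_i\chi_ia_i$ on $\Gamma_3$, with smooth $a_i$. This can be checked locally, and it is clear near $Z^3$ and where $\Omega\ne0$. Near $(\theta,-\theta,\zeta)$ the numerator of \eqref{m3} is
\[
\chi_1^2(\omega_1+\omega_2)+\omega_2(\chi_1+\chi_2)(\chi_2-\chi_1)\ ,
\]
and both $\omega_1+\omega_2$ and $\chi_2-\chi_1$ are divisible by $\Omega$. This proves the claim, so the cubic part is $O(R^2\sqrt{\cE_\chi})$.

Writing $X_t:=\sqrt{\cE_\chi(t)}$, we have obtained
\[
|X_T^2-X_0^2|\les R^2(X_T+X_0)+A\ .
\]
If $X_T+X_0\ge\sqrt A$, we divide by it and get $|X_T-X_0|\les\sqrt A$. Otherwise this bound is trivial. This proves \eqref{smooth}. To get \eqref{leak}, choose $\chi$ supported in $(\theta_*,\pi-\theta_*)$ and equal to $1$ on $[\theta,\pi-\theta]$. \qed

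\section{Optimality of the time scale}

Here we prove Theorem \ref{sharp}. For small $x>0$ define $y=x^3/2+O(x^5)$ by $\sin(x+y)=\tan x$. Then
\begin{equation}\label{res}
\sin y=\sin x\,\big(1-\cos(x+y)\big)\ ,\qquad\omega(2x+y)=2\omega(x)+\omega(\pi+y)\ .
\end{equation}
We call \emph{carriers} the six points $\pm x$, $\pm(\pi+y)$, $\pm(2x+y)$.

\begin{lemma}\label{carr}
Let $x$ be small enough. Then no sum of three or five carriers lies in $Z$. Moreover, if a point of $\T^4$ has $\sigma=\pi$ and $\Omega=0$, and three of its entries are carriers, then it is a permutation of $\pm(x,x,\pi+y,-2x-y)$.
\end{lemma}

\begin{proof}
Label the carriers by $\pm(1,0)$, $\pm(0,1)$, $\pm(2,1)$. Suppose that the labels of some carriers add up to $(l_1,l_2)$. Then their sum is $\equiv l_1x+l_2y$ and, by \eqref{res}, the sum of their sines is $l_1\sin x-l_2\sin y$. For an odd number of carriers $l_1+l_2$ is odd. So $l_1x+l_2y$ is small and nonzero, which proves the first claim.

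For three carriers $|l_2|\le3$, and $\Omega=0$ implies
\[
l_1\sin x-l_2\sin y=\pm\sin(l_1x+l_2y)\ .
\]
With the minus sign, the terms of order $x$ give $l_1=0$, and then $l_2=0$, which is excluded. With the plus sign, the terms of order $x^3$ give $l_2=(l_1^3-l_1)/6$. In the minus case we must be more precise: for $l_1=0$ the equation reads $l_2\sin y=\sin(l_2y)$, whose solutions by \eqref{sin} are $l_2=0$ (excluded) and $l_2=\pm1$. So in both cases $(l_1,l_2)$ is the label of a carrier.

The fourth entry is determined by its class modulo $\pi$ and by its sine, so it is the carrier with the opposite label. Four labels with zero sum either form two opposite pairs, in which case $\sigma=0$, or are those of the statement.
\end{proof}

Fix $x\in\pi\mathbb Q\cap(\frac34\theta_*,\theta_*)$. In this section the implicit constants depend only on $x$ and $V$, and we take $K=2$ in \eqref{eq}. Let $\Pi$ be a smooth real even function, with $\Pi^2=1$ near $Z$, whose zeros are simple and are exactly the carriers. Put $\phi:=\Pi^2$ and $f:=\omega\phi$, and define $m_2,m_3$ by \eqref{m2}, \eqref{m3}. Although $\phi$ is not a weight, $m_3$ is smooth on $\Gamma_3$, being equal to $\alpha/3$ near $Z^3$.

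\begin{lemma}\label{four}
On $\Gamma_4$, the symbol $a:=(\cN(m_2+m_3))_4$ fulfills $|a|\les|\Omega|+W$, where $W:=\sum_{i<j}|\Pi_i\Pi_j|$.
\end{lemma}

\begin{proof}
On $\{\sigma=0\}$ this follows from (D), since $a$ is odd and symmetric. On $\{\sigma=\pi\}$, by compactness and Lemma \ref{carr}, it is enough to work near $\xi=(x,x,\pi+y,-2x-y)$. There
\[
a=-\frac\beta4\sum_if_i+\frac{\alpha^2}{12}\sum_{i<j}\ \sum_{\eta\equiv\theta_i+\theta_j}\omega(\eta)\frac{f(\eta)+f_k+f_l}{\omega(\eta)+\omega_k+\omega_l}\ ,
\]
where $\{k,l\}$ is the complementary pair. The denominators do not vanish, by \eqref{O3}. The terms $(i,j,\eta)$ and $(k,l,-\eta)$ add up to
\[
\omega(\eta)\Big(\frac{f(\eta)+f_k+f_l}{\omega(\eta)+\omega_k+\omega_l}+\frac{-f(\eta)+f_i+f_j}{\omega(\eta)-\omega_i-\omega_j}\Big)\ .
\]
The two denominators differ by $\Omega$, so $|a|\les|\Omega|+|\sum f_i|$. Finally $\sum(\theta_i-\xi_i)=0$, whence
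\[
\Big|\sum f_i\Big|\les\sum(\theta_i-\xi_i)^2=-2\sum_{i<j}(\theta_i-\xi_i)(\theta_j-\xi_j)\les W\ .\qedhere
\]
\end{proof}

\noindent{\it End of the proof of Theorem \ref{sharp}.} By Dirichlet's theorem there are infinitely many $N_0$ such that $\frac\pi{N_0}\Z$ contains $x$ and a point $\tilde y$ with $|\tilde y-y|\les N_0^{-2}$. Repeating a solution periodically changes neither $\hat u$ nor $\cE/N$, so we may take $N=N_0$. The \emph{lattice carriers} are obtained from the carriers by replacing $y$ with $\tilde y$.

Let $\delta$ be small, let $N$ be large depending on $\delta$, and put $\eps:=\delta/N$ and $t_*:=\delta^3\eps^{-2}$. We take the datum
\[
\hat u(\pm x)=\hat u(\pm(\pi+\tilde y))=\eps\ ,\qquad\hat u=0\ \text{ elsewhere}.
\]
It fulfills \eqref{ini}, and $\cE=4N\eps^2$, so $t_*\le N/\cE$. At all times $\hat u=0$ on $Z$. Put
\[
\|u\|_*:=\sum_{\theta\notin Z}\frac{|\hat u(\theta)|}{|\sin\theta|}\ .
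\]
We work on the maximal interval $[0,t_1]\subset[0,t_*]$ on which $\|u\|_*\le2\|u(0)\|_*\les\eps$. There, because of the factor $\omega$, the term of degree $l$ in \eqref{eq} is $O(\eps^l)$ in this norm. The Taylor remainder is $O(\sqrt N\eps^7)=O(\eps^6)$, by the Cauchy--Schwarz inequality.

We first show that the energy stays on the carriers. On $\Gamma_4$ put $m_4:=-a/\Omega$ where $|\Omega|>W$, and $m_4:=0$ elsewhere. By Lemma \ref{four}, $m_4$ is bounded and $|a+\Omega m_4|\les W$. No smoothness is needed, since $\sum|\hat u|\les\eps$. Let
\[
Y^2:=\sum_\theta\Pi(\theta)^2|\hat u(\theta)|^2\ ,\qquad\cI:=\frac1N\sum_{n\text{ even}}[m_2+m_3+m_4]_n\ .
\]
By Lemma \ref{carr}, $\sum|\Pi_i|$ is bounded from below on $\Gamma_3$ and on $\Gamma_5$. Young's convolution inequality therefore gives
\[
|\cI-Y^2|\les\eps^2Y+\eps^4\ ,\qquad|\dot\cI|\les\eps^2Y^2+\eps^4Y+\eps^6\ .
\]
Since $Y(0)\les\eps N^{-2}\le\eps^2$, Gronwall's lemma yields $Y\les\eps^2$.

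The function $\Pi\sin\theta$ has simple zeros. The lattice points other than $Z$ and the lattice carriers are at distance at least $\pi/(2N)$ from them. By the Cauchy--Schwarz inequality, the contribution of these points to $\|u\|_*$ is $O(NY)=O(\delta\eps)$.

Next, for a lattice carrier $\xi$ put
\[
\Psi_\xi:=\hat u(\xi)+\frac{\alpha\omega(\xi)}2\sum_{\substack{\theta_1+\theta_2\equiv\xi\\ \theta_1,\theta_2\notin Z}}\frac{\hat u(\theta_1)\hat u(\theta_2)}{\omega(\xi)-\omega_1-\omega_2}\ .
\]
By \eqref{O3} the sum is a bounded quadratic form in the norm $\|\cdot\|_*$. Hence
\begin{equation}\label{Psi}
\Psi_\xi=\hat u(\xi)+O(\eps^2)\ ,\qquad\dot\Psi_\xi=i\omega(\xi)\Psi_\xi+\cT_\xi(u)+O(\eps^4)\ ,
\end{equation}
where $\cT_\xi$ is a cubic form bounded in the same norm. Let $u^{\rm lin}$ be the linear evolution of the datum. We conclude that
\[
\|u-u^{\rm lin}\|_*\les\delta\eps+\eps^2+t_*\eps^3\les\delta\eps\ .
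\]
For small $\delta$ this implies $t_1=t_*$. It also gives $\cT_\xi(u)=\cT_\xi(u^{\rm lin})+O(\delta\eps^3)$.

Finally take $\xi=2x+\tilde y$. Only the three orderings of $(x,x,\pi+\tilde y)$ contribute to $\cT_\xi(u^{\rm lin})$. By \eqref{res}, up to $O(N^{-2})$ their total coefficient is
\[
\frac{i\omega(\xi)}2\Big(3\beta+\alpha^2\big(D(x,x)+2D(x,\pi+y)\big)\Big)\ ,
\]
where
\[
D(\theta_1,\theta_2):=\sum_{\eta\equiv\theta_1+\theta_2}\frac{\omega(\eta)}{\omega_1+\omega_2-\omega(\eta)}=\frac{1+\cos(\theta_1+\theta_2)}{\sin\theta_1\sin\theta_2}\ .
\]
Now $D(x,x)=2\cot^2x$, and $D(x,\pi+y)=-1/\sin^2x$ by \eqref{res}. So the bracket equals $3\beta-2\alpha^2$. The phase mismatch accumulated up to $t_*$ is $O(N^{-2}t_*)=O(\delta)$. Integrating \eqref{Psi}, we obtain
\[
|\hat u(\xi,t_*)|\ge\Big(\tfrac12\omega(\xi)\,|3\beta-2\alpha^2|-C\delta\Big)\delta^3\eps-C\eps^2\gtrsim\delta^3\eps\ .
\]
Since $\xi>\frac32\theta_*$, \eqref{Ek} gives $\cE_{\ge3\theta_*/2}(t_*)\gtrsim\delta^6\cE$. \qed

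\appendix
\section{Proof of Lemma \ref{flux}}\label{app}

The formula for $\mean m$ is immediate. In this appendix $\omega,v,\phi,\phi'$ are evaluated at $\theta$, unless they carry a subscript $\eta$ or $\zeta$. Put $k_d:=J_d-vm_d$ and
\[
X_\eta:=(\eta,-\theta,-\theta)\ ,\qquad X_\zeta:=(\zeta,\theta,-\theta)\ ,\qquad X:=(\theta,\theta,-\theta,-\theta)\ .
\]
One has $k_2(\xi,-\xi)=(v(\xi)-v)\phi(\xi)$, and $k_2=0$ on $\{\sigma=\pi\}$. So $\mean{J-vm}$ starts at order $\eps^4$, and $U^{(3)}$ does not contribute at this order. Since $k_2$ and $k_3$ are even, the coefficient of $\eps^4$ is
\begin{equation}\label{coef}
\sum_\eta\Big(2z_\eta^2(v_\eta-v)\phi_\eta+6z_\eta k_3(X_\eta)\Big)+\sum_\zeta\Big(z_\zeta^2(v_\zeta-v)\phi_\zeta+6z_\zeta k_3(X_\zeta)\Big)+6k_4(X)\ .
\end{equation}
Put $\Omega_\eta:=\omega_\eta-2\omega$. Formula \eqref{m3} gives
\[
\mu_\eta:=m_3(X_\eta)=\frac\alpha3\,\frac{\omega_\eta\phi_\eta-2\omega\phi}{\Omega_\eta}\ ,\qquad
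\mu_\zeta:=m_3(X_\zeta)=\frac\alpha3\,\frac{2v_\zeta\phi_\zeta-2v\phi-\omega\phi'}{2(v_\zeta-v)}\ ,
\]
the second value being the limit along $(\zeta+s,\theta-s,-\theta)$ as $s\to0$.

Near $X_\eta$, $X_\zeta$ and $X$ the source vanishes, so $\Omega m_d+(\cN m)_d=\omega(\sigma)j_d$. We differentiate this identity at $X_\eta$ along $(2,1,1)$, at $X_\zeta$ along $(0,1,1)$, and at $X$ along $(1,1,1,1)$. We use \eqref{Nm2}, the evenness of $m_3$, and
\[
(\cN m_3)_4=\frac\alpha4\sum_{i<j}\ \sum_{\xi\equiv\theta_i+\theta_j}\omega(\xi)\,m_3(\xi,\theta_k,\theta_l)\ .
\]
Denoting by $\dot\mu_\eta$ the derivative of $m_3$ at $X_\eta$ along $(2,1,1)$, we find
\begin{align*}
8k_3(X_\eta)&=4(v_\eta-v)\mu_\eta+\Omega_\eta\dot\mu_\eta+\frac\alpha3\big(4v_\eta\phi_\eta+12v\phi+2\omega\phi'\big)\ ,\\
k_3(X_\zeta)&=\frac\alpha3\big(v_\zeta\phi_\zeta+v\phi\big)\ ,\\
8k_4(X)&=\frac\alpha2\sum_\eta\big(4v_\eta\mu_\eta+\omega_\eta\dot\mu_\eta\big)+4\alpha\sum_\zeta v_\zeta\mu_\zeta+\beta\big(6v\phi+\omega\phi'\big)\ .
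\end{align*}
Thus \eqref{coef} is a linear combination of $\dot\mu_\eta$, $\phi_\eta$, $\phi_\zeta$, $\phi'$ and $\phi$, with coefficients independent of the weight. We compute them using $z_\eta\Omega_\eta=-\frac\alpha2\omega_\eta$, which is \eqref{z}.

The coefficient of $\dot\mu_\eta$ is $\frac34(z_\eta\Omega_\eta+\frac\alpha2\omega_\eta)=0$.

The value $\phi_\eta$ enters $\mu_\eta$ with the factor $-\frac23z_\eta$. So its coefficient is
\[
2z_\eta^2(v_\eta-v)+\tfrac34\Big(-\tfrac83z_\eta^2(v_\eta-v)+\tfrac43\alpha z_\eta v_\eta-\tfrac43\alpha z_\eta v_\eta\Big)=0\ .
\]
The coefficient of $\phi_\zeta$ is
\[
(v_\zeta-v)z_\zeta^2+2\alpha v_\zeta z_\zeta+\frac{\alpha^2v_\zeta^2}{v_\zeta-v}=(v_\zeta-v)y_\zeta^2\ .
\]
Since $\sum_\eta z_\eta=\alpha\cot^2\theta$ and $\sum_\zeta v_\zeta/(v_\zeta-v)=2/\sin^2\theta$, the coefficient of $\phi'$ is
\[
\frac\omega4\Big(2\alpha\sum_\eta z_\eta-2\alpha^2\sum_\zeta\frac{v_\zeta}{v_\zeta-v}+3\beta\Big)=-\gamma(\theta)\ .
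\]
The coefficient of $\phi$ defines $\Theta$. \qed

\medskip
\noindent\emph{Correction to the proof of Lemma \ref{carr}.} The clause ``and then $l_2=0$, which is excluded'' should be deleted. With the minus sign one gets $l_1=0$ and $l_2=\pm1$, as shown two sentences later; with the plus sign one gets $(l_1,l_2)=\pm(1,0)$ or $\pm(2,1)$.

\end{document}
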